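\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\server}{\textsc{Line-Server}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Nearly Tight Bounds for the Online Reordering Buffer Problem\\ on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the reordering buffer problem, a server has to visit a sequence of requested points, and it may use a buffer with $k$ slots to change their order. The cost is the distance it travels. On a line of $n$ evenly spaced points, this models the scheduling of a disk arm. Let $\kappa=\min\{k,\log n\}$. Since the work of Gamzu and Segev (2007), the best bounds on the competitive ratio on the line have been $2.154$ and $O(\kappa)$, and it has been open whether a constant ratio is possible.

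We show that it is not, and we determine the deterministic ratio up to a factor of $O(\log\log\kappa)$. We give a deterministic algorithm with ratio $O(\log\kappa)=O(\min\{\log k,\log\log n\})$, an exponential improvement in both parameters. We prove lower bounds of $\Omega(\log\kappa/\log\log\kappa)$ for deterministic algorithms and $\Omega(\log\log\kappa)$ for randomized ones. As a function of $k$, the best previous deterministic lower bound in any metric space was $\Omega(\sqrt{\log k/\log\log k})$.
\end{abstract}

\section{Introduction}

In the reordering buffer problem (RBP), requests for points of a metric space arrive one at a time, and a server must visit each of them. The server can postpone requests by keeping them in a buffer with $k$ slots. When all slots are taken, it has to serve a request before it reads another. The cost is the distance it travels. An online server does not see the unread part of the input, and it is compared with the best offline server that has the same buffer.

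The line with $n$ evenly spaced points is one of the motivating cases: the points are the tracks of a disk, and the server is the arm. Khandekar and Pandit~\cite{KP} gave a randomized $O(\log^2 n)$-competitive algorithm for it. Gamzu and Segev~\cite{GS} gave a deterministic $O(\log n)$-competitive algorithm and a lower bound of $2.154$. A ratio of $O(k)$ is possible in every metric, so the best known ratio on the line is $O(\kappa)$, where
\[
\kappa=\min\{k,\log n\}.
\]
Englert~\cite{E} later simplified the $O(\log n)$ analysis. Introducing that note, van Stee~\cite{vS} asked for a constant-competitive algorithm or a proof that none exists.

There is a known obstacle to improving the upper bound. Barman, Chawla and Umboh~\cite{BCU} showed that on a long line, shrinking the buffer from $k$ to $k/4$ can raise the optimal cost by a factor of $\Omega(k)$. Bienkowski et al.~\cite{B+} proved a gap of $\Omega(\kappa)$ for every constant shrinking factor. Hence no analysis can beat $O(\kappa)$ if, like that of~\cite{GS}, it also works against an optimum whose buffer is larger by a constant factor.

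We prove three bounds for the line, none of which uses extra buffer space.
\begin{itemize}
\item There is a deterministic $O(\log\kappa)$-competitive algorithm (Theorem~\ref{thm:upper}).
\item Every deterministic algorithm has ratio $\Omega(\log\kappa/\log\log\kappa)$ (Theorem~\ref{thm:det}).
\item Every randomized algorithm has ratio $\Omega(\log\log\kappa)$ (Theorem~\ref{thm:rand}).
\end{itemize}
Thus no algorithm is constant-competitive. The deterministic ratio is $(\log\log n)^{1-o(1)}$ when $k\ge\log n$, and $(\log k)^{1-o(1)}$ when $k\le\log n$. We do not close the remaining factor of $\log\log\kappa$, and we leave open whether randomization helps substantially.

\paragraph{Other Related Work:}
RBP was introduced by R\"acke, Sohler and Westermann~\cite{RSW} for the uniform metric. For that metric, Adamaszek et al.~\cite{ACER} gave a deterministic $O(\sqrt{\log k})$-competitive algorithm. They also proved lower bounds of $\Omega(\sqrt{\log k/\log\log k})$ for deterministic algorithms and $\Omega(\log\log k)$ for randomized ones. The latter is tight~\cite{AR}. To our knowledge, no stronger lower bound was known for any metric.

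Englert, R\"acke and Westermann~\cite{ERW} gave the first polylogarithmic ratio for general metrics. Englert and R\"acke~\cite{ER} obtained $O(\log D+\log k)$ on trees of hop-diameter $D$, and a randomized ratio of $O(\log n\log k)$ in general. Kohler and R\"acke~\cite{KR} obtained $O(\log\Delta+\min\{\log n,\log k\})$ for aspect ratio $\Delta$. On the line, none of these is better than $O(\log n)$.

\paragraph{Techniques:}
We start from the terminals of Barman et al.~\cite{BCU}: every window of $2k+1$ requests determines a point that all solutions visit. Our server follows these points with a lag of one window, and we call the current one the \emph{base}. Requests close to the base are handled by a version of the moving partition of~\cite{GS}, restricted to $O(\log\kappa)$ distance scales.

The other requests are grouped by location, and each group accumulates a penalty until it is worth a trip. Such counters are standard~\cite{RSW,ERW}. The difficulty is to avoid paying once for every distance scale. We use the fact that the two buffers have the same size. When ours is full, each request that we served before the optimum is balanced by one that the optimum served before us. This pays for a trip unless the optimum follows soon after it, which typically means that the base speeds up sharply. At each speed, such events can be charged to the movement of the base for all scales at once, and only $O(\log\kappa)$ speeds matter. A separate system of queues collects the groups from which the base moves away.

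For the lower bounds, we turn the gap instances of~\cite{BCU,B+} into a test: a server that is short of $\Delta$ slots pays $\Omega(\Delta)$ times the normal cost, even when $\Delta$ is much smaller than $k$. We then create a shortage by placing requests at exponentially spaced depots, in geometrically growing bursts. Growing bursts are also the idea behind the uniform-metric lower bounds of~\cite{ACER}.

\section{Notation}

The metric consists of $n\ge2$ consecutive integers. A server \emph{holds} a request if it has read it and not yet served it. It may move and serve at any time, it may read only while it holds fewer than $k$ requests, and it must serve everything in the end. We write $\OPT$ for an optimal offline server and for its cost. An algorithm is $c$-competitive if its expected cost on every fixed input is at most $c\cdot\OPT$ plus a term independent of the input. In the analysis, after each request is read, $\OPT$ acts first and the online server second. Logarithms are to base $2$.

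As in~\cite{BCU}, we divide the input into \emph{windows} of $2k+1$ consecutive requests; the last may be shorter. Window $w$ also denotes the time from the reading of its first request until both servers have responded to its last. The last window includes the final moves of $\OPT$.

A \emph{cell} is an interval $I=[i2^s,(i+1)2^s)$ with $i,s\in\mathbf Z$, and its \emph{size} is $|I|=2^s$. For integers $x\ne p$, let $\cell(x,p)$ be the largest cell $I$ that contains $x$ and satisfies $\dist(p,I)\ge2|I|$. All integers in $I$ are given the same cell. By maximality,
\begin{equation}\label{eq:cell}
2|I|\le\dist(p,I)<5|I|,\qquad |x-p|<6|I|,\qquad |I|\ge 1/4 .
\end{equation}
In particular, one unit of distance is always $O(|I|)$.

\section{Reduction to a Moving Base}

Let $b_1$ be the starting point, and let $b_{w+1}$ be the median of the requests of window $w$. Let $\rho_w$ be the distance that $\OPT$ travels in windows $w-1$ and $w$. It is an integer, and $\sum_w\rho_w\le2\OPT$. The next lemma is the line case of~\cite[Lemma~1]{BCU}.

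\begin{lemma}\label{lem:base}
Throughout window $w$, $\OPT$ is within distance $\rho_w$ of $b_w$. If $w$ is not the last window, then $|b_{w+1}-b_w|\le\rho_w$.
\end{lemma}

\begin{proof}
A complete window has $k+1$ requests at or to the left of its median, and $k+1$ at or to the right. $\OPT$ serves one of each kind during the window, so it visits the median. Hence it visits $b_w$ in window $w-1$ (or starts there) and $b_{w+1}$ in window $w$.
\end{proof}

The \emph{base} $b$ is at $b_w$ during window $w$. Between windows $w$ and $w+1$ it walks to $b_{w+1}$ in unit \emph{steps}. This walk can be computed online and has at most $2\OPT$ steps. For most of the analysis, we need only the following information about $\OPT$.

\begin{definition}[Covered request]
Let $j$ be a request for $x$ that is read in window $w_0$. Let $o(j)$ be the first $w\ge w_0$ with $|x-b_w|\le\rho_w$. The request is \emph{covered} as soon as it has been read and window $o(j)$ has begun. A request that has been read and is not covered is \emph{uncovered}.
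\end{definition}

By Lemma~\ref{lem:base}, $o(j)$ exists and $\OPT$ holds every uncovered request. So at most $k$ requests are uncovered at any time, and $O(k)$ requests share any value of $o(j)$.

\begin{definition}[Range and height]
The \emph{range} of a time interval is the length of the segment that the base visits during it. The \emph{height} of a step from $x$ to $x\pm1$ is the largest distance from $x$ that the base reaches before it next returns to $x$, or before the end if it never returns.
\end{definition}

\begin{lemma}\label{lem:height}
A time interval of range $s$ contains at least $s/2$ steps of height at least $s/2$, and at most $2s$ steps of height greater than $s$.
\end{lemma}

\begin{proof}
The base goes from one end of the segment to the other. On this trip, the last crossings of the $s$ edges have heights at least $s,s-1,\dots,1$. For the second claim, a step has height at most $s$ if the same edge is crossed again in the same direction later in the interval. This leaves at most two steps per edge.
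\end{proof}

\section{The Online Algorithm}

Let $C$ be a large constant, to be fixed at the end of this section. Until then, constants hidden by $O(\cdot)$ do not depend on $C$. We set
\[
L=\lceil\log n\rceil+C,\qquad \theta=\max\{1,k/L^2\},\qquad \lambda=1+\lceil\log(k/\theta)\rceil,\qquad \Gamma=C\lambda,\qquad \tau=36000 .
\]
Since $k/\theta=\min\{k,L^2\}$, it suffices to prove a ratio of $O(\Gamma)$.

\subsection{The server}

The algorithm \server{} maintains a \emph{radius} $R$, which is $0$ at the start of each window. The \emph{ball} is $[b-R,b+R]$, and between operations the server is at a point $p$ of the ball. There is also a \emph{clock}, a variable that advances only when the algorithm says so.

A \emph{bin} consists of a cell, a nonempty set of held requests in that cell, and a counter. Its size is the size of the cell. To \emph{file} a request for $x$ is to add it to the open bin on $\cell(x,b)$, first opening one with counter $0$ if there is none. A bin loses no requests until it is closed. An open bin is \emph{heavy} if it has at least $\theta$ requests.

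\paragraph{Reading a request.}
\begin{enumerate}
\item If the request lies in the ball, call it \emph{near}; if moreover $R=0$, serve it at once. If it lies outside the ball, file it.
\item If $k$ requests are now held, play one \emph{round}, as described below.
\item Let $R'$ be the largest value in $\{0,1,2,4,\dots\}$ such that the amount \emph{spent} in this window is at least $\Gamma R'$. If $R'>R$, set $R=R'$, serve all near requests, serve and close all open bins whose cells meet the new ball, and return to $b$.
\end{enumerate}
A \emph{phase} is a maximal part of a window during which $R$ is constant.

\paragraph{Playing a round.}
Let $c$ be the number of near requests. If $c\ge\theta$, we plan a \emph{near move} as follows. Let $\delta=R/2^\lambda$. The near requests within distance $\delta$ of $p$ form the \emph{central group}. For every other near request $x$, the near requests in $\cell(x,p)$ form a group. These cells have sizes between $\delta/6$ and $R$, so there are at most $\ell=O(\lambda)$ groups. The near move serves a largest group, which has at least $c/\ell$ requests. For the central group, it visits the requests along a path of length at most $3\delta$. For any other group, it goes straight to the farthest request of the group. The server stays where the move ends. Let $d\le2R$ be the length of the planned move.

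Now run the clock, with a time limit of $d/c$ if $c\ge\theta$ and with no limit otherwise. While it runs, the counter of each heavy bin grows at a rate equal to its number of requests.
\begin{itemize}
\item If the counter of a bin on a cell $I$ is at $\tau|I|$ at or before the limit, stop the clock at the first such instant and \emph{fire} one such bin: serve its requests, close it, and return to $p$. This spends $|I|$.
\item Otherwise make the near move. This spends $d$.
\end{itemize}

\paragraph{Moving the base.}
After each window but the last, serve the near requests, return to $b$, and walk with the base. After each step of the walk do the following.
\begin{enumerate}
\item \emph{Flush} every queue in which all bins are ripe, that is, serve its requests and return to $b$.
\item Close every open bin with $\dist(b,I)<|I|$. Serve its requests at $b$, and file the others again.
\item Close every open bin with $\dist(b,I)>8|I|$, and \emph{defer} it.
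\end{enumerate}
Deferred bins wait in queues. To defer a bin of size $r$ with $m$ requests, let $G$ be the largest power of two with $1\le G\le L$ and $m4^{G-1}\le\theta$, or let $G=1$ if there is none. Add the bin to queue $(G,\lfloor(\log r)/G\rfloor)$. If that queue now has $4^{G-1}$ bins, flush it. In particular, bins with $G=1$ are served at once. A deferred bin of size $r$ is \emph{ripe} from the first time the base is at distance at least $r$ from where it was at the deferral.

When the input ends, close all bins and serve whatever is left.

\medskip
Let $X_N$ and $X_F$ be the total amounts spent on near moves and on firings, and let $X=X_N+X_F$. We write $\sum R$ for the sum of the radii of all phases. During a round, a held request is \emph{light} if it is in a queue, or in an open bin that is not heavy, or if it is near and $c<\theta$.

\begin{lemma}\label{lem:inv}
The following hold between operations.
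\begin{enumerate}
\item[(a)] Every open bin satisfies $|I|\le\dist(b,I)\le8|I|$, and its requests lie outside the ball. There are $O(L)$ sizes and $O(1)$ open bins of each size. The cells of at most four open bins contain any given point. The successive bins of a request have strictly decreasing sizes.
\item[(b)] The number of light requests is $O(k/L)$, and is at most $k/2$ for large $C$. Every round serves a request, so the buffer never overflows.
\item[(c)] $\sum R\le2X/\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:cell} and the closing rules. Note that an open bin whose cell contains $x$ has size between $|x-b|/9$ and $|x-b|$.

For (b), if $\theta=1$, then all open bins are heavy and all deferred bins have $G=1$, so no request is light. Otherwise $\theta=k/L^2$. There are $\sum_G O(L/G)=O(L)$ queues and $O(L)$ open bins, and each has fewer than $\theta$ light requests. This gives the bound. It follows that a round with $c<\theta$ has a heavy bin, so it ends in a firing.

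For (c), the positive radii in a window are distinct powers of two, and the largest is at most the amount spent in that window divided by $\Gamma$.
\end{proof}

\subsection{Deferred bins}

The \emph{span} of a deferred bin is the time from its opening until it is ripe or served. If the bin has size $r$, the base stays within $O(r)$ of its cell during the span. We first attach each deferred request to a part of the cost of $\OPT$.

\begin{lemma}\label{lem:anchor}
For a sufficiently large absolute constant $c_0$, there is a set of \emph{anchors}, each with a weight $H$ and a time interval of range at most $c_0H$, and an assignment of the requests of deferred bins to anchors, such that:
\begin{enumerate}
\item[(a)] the total weight is $O(\OPT)$, and each anchor is assigned $O(k)$ requests;
\item[(b)] if a request of a bin is assigned to an anchor of weight $H$, then the bin has size at most $H$ and its span lies in the interval of the anchor.
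\end{enumerate}
\end{lemma}

\begin{proof}
Each anchor is placed at a moment in time. Its interval is the longest one around that moment in which the base stays within $c_0H/2$ of its position at that moment. Consider a request $j$ for $x$ in a deferred bin of size $r$, and let $w=o(j)$. For (b), it suffices that $r\le H$ and that the base stays within $O(H)$ of $x$ between the deferral and the anchor.

We place an anchor of weight $\rho_w$ at the end of each window $w$. It will receive only requests with $o(j)=w$, so these anchors satisfy (a).

Suppose that window $w$ precedes the deferral. At the end of the window, $j$ is in a bin of size at most $|x-b_w|\le\rho_w$. Its later bins are smaller. So $r\le\rho_w$, and the base stays within $O(\rho_w)$ of $x$ until the deferral. We assign $j$ to the anchor of window $w$.

Suppose instead that window $w$ follows the deferral. By symmetry, let $x$ lie to the left of the base. The base cannot reach $x$ before window $w$, since Lemma~\ref{lem:base} would then give $o(j)<w$. Let $D>8r$ be the largest distance between $x$ and the base from the deferral until window $w$. If $\rho_w\ge D/2$, we again use the anchor of window $w$. Otherwise we place an anchor at the first moment $P$ of this period at which the distance is $D$, and assign $j$ to it. Its weight $H$ is the largest value of $D$ among its requests. These requests are all uncovered at $P$, so there are at most $k$ of them. In both cases (b) holds.

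It remains to add up the weights of the anchors $P$. Take the request with $D=H$, and consider the period from the opening of its bin until window $w$. In this period, $P$ is the first moment at which the base is rightmost. The base moves right by more than $H-6r>H/4$ before $P$, and left by more than $H/2$ after $P$. For each of the $\lceil H/4\rceil$ edges immediately to the left of its position at $P$, take the last crossing before $P$. The height of this step is first attained at $P$, so the step determines $P$. Different anchors therefore use different steps, and their total weight is at most $8\OPT$.
\end{proof}

We also take $c_0$ large enough that the span of a bin of size $r$ has range at most $c_0r$.

\begin{lemma}\label{lem:flush}
The flushes cost $O(\lambda\OPT)$ in total.
\end{lemma}

\begin{proof}
Fix a queue $(G,i)$ and let $a=2^{iG}$. The bins that enter it have sizes in $[a,2^{G-1}a]$. Let $N$ be the number of steps that have height at least $a/2$ and lie in the span of at least one of these bins.

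We first show that the flushes of this queue cost $O(N)$. Between the opening and the deferral of a bin of size $r$, the base moves by more than $3r$. By Lemma~\ref{lem:height}, this period contains at least $r$ of the $N$ steps. Only $O(G)$ of the bins are open at a time, so their total size is $O(GN)$.

Consider a flush. Let $r$ be the largest size in the queue, and let $s$ be the range of the period since the queue last became nonempty. The flush costs $O(s+r)$. Every step of the period is taken while some bin in the queue is not ripe, so it lies in a span. If $s\ge r$, the period contains at least $s/2$ of the $N$ steps. The periods are disjoint, so these flushes cost $O(N)$. If $s<r$, then the largest bin is not ripe, so the queue has $4^{G-1}$ bins. Their total size is at least $4^{G-1}a\ge Gr$. Hence these flushes also cost $O(N)$.

Next we bound $N$. Only $O(1)$ queues have $2G>L$, and for them we use $N\le2\OPT$. In any other queue, the choice of $G$ implies that every bin has more than $\theta/16^G$ requests. Let $B=2^{5G+\lambda}a$, and call a step \emph{tall} if its height exceeds $c_0B$. Let $H_j$ be the weight of the anchor of request $j$. For a bin of size $r$ there are two cases.
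\begin{itemize}
\item Some request $j$ of the bin has $H_j\le B$. Then $H_j\ge a$, and the span lies in the interval of that anchor. By Lemma~\ref{lem:height}, the whole interval has $O(H_j)$ tall steps.
\item All its requests have $H_j>B$. The span has $O(r)$ tall steps, and summing over the requests of the bin gives
\[
\sum_j \frac{H_j}{k}\ \ge\ \frac{\theta}{16^G}\cdot\frac{B}{k}\ \ge\ 2^Ga\ \ge\ r .
\]
\end{itemize}
Therefore
\[
N\ \le\ \#\{\text{steps of height in }[a/2,\,c_0B]\}\ +\ O\Big(\sum_{\text{anchors with }a\le H\le B}H\Big)\ +\ O\Big(\sum_{j\text{ entering the queue}}H_j/k\Big).
\]
Summed over all queues, the last term is $O(\OPT)$ by Lemma~\ref{lem:anchor}(a). For fixed $G$, a given height or weight lies in $[a/2,c_0B]$ for $O(1+\lambda/G)$ values of $i$. If $\theta=1$, only $G=1$ is used. Otherwise there are at most $1+\log L\le\lambda$ values of $G$. In both cases each step and each anchor is counted $O(\lambda)$ times.
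\end{proof}

\subsection{Covered requests}

We now bound the buffer space that our server gives to covered requests. For a bin $I$, let $z(I)$ be its number of covered requests when it closes. Summing over all bins ever opened, we define
\[
Z=\sum_I|I|\min\{1,z(I)/\theta\}.
\]

\begin{lemma}\label{lem:Z}
$Z=O(\Gamma\OPT)$.
\end{lemma}

\begin{proof}
Let $z_w(I)$ count those of the $z(I)$ requests that have $o(j)=w$. It suffices to show, for each $w$, that $\sum_I|I|\min\{1,z_w(I)/\theta\}=O(\Gamma\rho_w)$. Consider the bins with $z_w(I)>0$. Each closes during or after window $w$, and has a request within $\rho_w$ of $b_w$. By Lemma~\ref{lem:inv}(a), each has size at most $\rho_w$. In particular we may assume $\rho_w\ge1$.

First take the bins that close during window $w$. After a phase with $R\ge\rho_w$ has begun, no open bin has a request within $\rho_w$ of $b_w$. Before any round with $R<\rho_w$, less than $2\Gamma\rho_w$ has been spent in the window. So the bins that fire have total size at most $(2\Gamma+1)\rho_w$. Those closed at the start of a phase with $R<\rho_w$ have total size $O(R)$, and these bounds sum to $O(\rho_w)$. Those closed at the start of the first phase with $R\ge\rho_w$, or at the end of the input, contribute $O(\rho_w)$.

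Now take the bins that close after window $w$. We claim that at most four of them are on the same cell $J$. At the end of window $w$, each of their requests with $o(j)=w$ is in an open bin whose cell contains $J$. There are at most four such bins. The requests of any one of them that lie in $J$ stay together for as long as their cell contains $J$. This proves the claim.

Hence the bins of size $r$ contribute $O(\rho_w)$. They also contribute $O(kr/\theta)$, since there are $O(k)$ requests with $o(j)=w$ and each enters at most one bin of size $r$. The sum of $\min\{\rho_w,kr/\theta\}$ over powers of two $r\le\rho_w$ is $O(\lambda\rho_w)$.
\end{proof}

While the clock runs, let $y$ be the number of light requests plus the number of covered requests in heavy bins. Let $Y$ be the integral of $y$ over clock time.

\begin{lemma}\label{lem:Y}
$Y=O(Z+\OPT+X/L)$.
\end{lemma}

\begin{proof}
The counter of a bin $I$ never exceeds $\tau|I|$, so the bin is heavy for clock time at most $\tau|I|/\theta$. Its covered requests thus contribute at most $\tau|I|\min\{1,z(I)/\theta\}$ while it is heavy. These terms sum to $\tau Z$.

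By Lemma~\ref{lem:inv}(b), the number of light requests is $O(1/L)$ times the number of other held requests. We bound the integral of the latter. In a round with $c\ge\theta$, the near requests contribute at most $d$. If the round fires a bin $I$, then $d\le2R<18|I|$, because the requests of $I$ lie outside the ball and within $9|I|$ of $b$. Hence
\begin{equation}\label{eq:near}
\int c\cdot\mathbf 1[c\ge\theta]\ \le\ X_N+18X_F .
\end{equation}
The heavy bins contribute at most $\tau\sum_I|I|$. The bins closed by firing, at the start of a phase, or at the end of the input have total size $O(X_F+\sum R+\OPT)$. During the life of any other bin $I$, the base moves by at least $|I|$. So these bins have total size $O(\OPT)$ for each of the $O(L)$ sizes. Altogether the light requests contribute $O((X+L\OPT)/L)$.
\end{proof}

\subsection{Firings}

Suppose that a bin of size $r$ with $m$ requests fires at clock time $t$. We call the firing \emph{hasty} if one of these requests is uncovered at the firing and becomes covered before the clock reaches $t+36r/m$.

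\begin{lemma}\label{lem:hasty}
The hasty firings have total size $O(\lambda\OPT)$.
\end{lemma}

\begin{proof}
We have $\theta\le m\le k$, so it suffices to prove a bound of $O(\OPT)$ for the hasty firings with $M\le m<2M$. We consider only these. Such a bin has been open for clock time at least $\tau r/(2M)$. Consequently:
\begin{quote}
$(*)$ In a clock interval of length $36r/M$, there is at most one firing on a given cell of size $r$.
\end{quote}
For each firing, choose a request that makes it hasty. Let $w$ be the window at whose start this request becomes covered.

Suppose first that, until window $w$, the base stays at distance less than $r/2$ from its position at the firing. Then the cell is at distance between $r/2$ and $9r$ from $b_w$, and so $r\le2\rho_w$. By $(*)$ there are $O(1)$ such firings for each $w$ and $r$. Their total size is $O(\sum_w\rho_w)$.

From now on we consider only the remaining firings. The \emph{fast period} of a firing runs from the firing until the base is first at distance at least $r/2$ from its position at the firing. Its clock length is at most $36r/M$. The \emph{full period} runs from the opening of the bin to the end of the fast period. Its clock length is at least $\tau r/(2M)$. Its range is at most $26r$, since the base stays within $8r+r/2+1\le12.5r$ of the cell.

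Fix a firing of size $r$ with fast period $F$. Call a step of $F$ \emph{private} to this firing if it lies in no full period of a firing of size at most $r/1024$. We claim that there are at least $r/4$ private steps. Among these smaller full periods that meet $F$, choose a minimal subfamily with the same union. No moment lies in three of its members, so at most four of them are not contained in $F$. The others have total clock length at most $72r/M$, and thus total size at most $144r/\tau=r/250$. The net displacement of the steps of $F$ that are not private is at most the sum of the ranges of the chosen periods, which is at most
\[
26\,(r/250+4r/1024)<r/4 .
\]
The net displacement over $F$ is at least $r/2$, so the claim follows.

If a step is private to two firings, their sizes differ by a factor less than $1024$. For each size $r$, only $O(1)$ cells are close enough to the step, and by $(*)$ each accounts for at most one firing. So each step is private to $O(1)$ firings, and the total size is $O(\OPT)$.
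\end{proof}

\begin{lemma}\label{lem:fire}
$X_F=O(Z+Y+X_N+\lambda\OPT)$.
\end{lemma}

\begin{proof}
Let $A$ be the integral, over clock time, of the number of uncovered requests that our server has already served. While the clock runs, our server holds $k$ requests and at most $k$ requests are uncovered. So the number of uncovered requests it has served is at most the number of covered requests it holds. By \eqref{eq:near},
\[
A\le Y+X_N+18X_F .
\]
Divide the size $r$ of a firing that is not hasty equally among its $m\ge\theta$ requests. Over all such firings, the shares of covered requests sum to at most $Z$. Each uncovered request contributes at least $36r/m$ to $A$. By Lemma~\ref{lem:hasty},
\[
X_F\le Z+A/36+O(\lambda\OPT)\le Z+(Y+X_N)/36+X_F/2+O(\lambda\OPT).\qedhere
\]
\end{proof}

\subsection{Near moves}

\begin{lemma}\label{lem:near}
$X_N=O(Y+\lambda\OPT+\lambda\sum R)$.
\end{lemma}

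\begin{proof}
Each near move serves at least $\theta/\ell$ requests that were read in the current phase. So a phase has $O(\ell k/\theta)$ near moves, and those for the central group cost $O(\ell\delta k/\theta)=O(\lambda R)$.

Consider a move for a cell $J$. Its length $d$ is less than $6|J|$. Let $q$ be the position of $\OPT$. We describe moves to the right; moves to the left are symmetric. Let $\alpha$ be the left end of $J$, and let $S=(\alpha-|J|/4,\alpha)$. The segment $S$ lies in the ball. Let $u$ be the number of uncovered requests outside the ball, whether or not our server has served them. During a phase, $u$ never decreases. We put the move in the first of the following cases that applies.

\emph{Case 1: $q\ge\alpha-|J|/4$.} Since $p\le\alpha-2|J|$ and the move ends in $J$, it decreases $|p-q|$ by at least $|J|/2\ge d/12$. At the start of window $w$ we have $|p-q|\le\rho_w$. During the window this distance grows only through moves of $\OPT$, through other near moves, and by at most $R$ at the start of a phase. So the total length in this case is $O(\OPT+\sum R)$ plus $12$ times the length of all other near moves.

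\emph{Case 2: $\OPT$ has already served a request of the group.} This request was read in the current phase, and after any previous near move for $J$. Since then, $\OPT$ has visited $J$ and then crossed $S$. The segments $S$ of different cells of the same size are disjoint. So for each size, the length of these moves in a phase is at most a constant times the distance $\OPT$ travels in the phase. A phase uses $O(\lambda)$ sizes, which gives $O(\lambda\OPT)$ in total.

\emph{Case 3: $k-u\ge2c$.} Our server holds $k-c$ requests that are not near. Those not counted by $y$ are uncovered and lie outside the ball. Thus $y\ge k-c-u\ge c$. The clock runs for time $d/c$ in this round, so the round contributes at least $d$ to $Y$.

\emph{Case 4: otherwise.} The group has at least $c/\ell>(k-u)/(2\ell)$ requests. $\OPT$ holds all of them, and $S$ separates them from $\OPT$. Fix a point $e$ of the ball, and a maximal part of the phase in which $\OPT$ stays on one side of $e$. Consider the moves of this case in that period that have $e\in S$, and let $u^*$ be the value of $u$ at the last one. At that time $\OPT$ still holds all their groups, as well as $u^*$ requests outside the ball. The groups are disjoint, and each has more than $(k-u^*)/(2\ell)$ requests. So there are at most $2\ell$ such moves. Integrating over $e$, the sum of $|J|/4$ over the moves of this case in the phase is at most $2\ell(2R+D)$, where $D$ is the distance $\OPT$ travels in the phase. The total is $O(\lambda\sum R+\lambda\OPT)$.
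\end{proof}

Lemmas~\ref{lem:Z}, \ref{lem:Y}, \ref{lem:fire} and~\ref{lem:near}, together with Lemma~\ref{lem:inv}(c), give
\[
X=O\big(\Gamma\OPT+X/L+\lambda X/\Gamma\big)=O(\Gamma\OPT+X/C).
\]
We now fix $C$ so large that Lemma~\ref{lem:inv}(b) holds and the last term is at most $X/2$. Then $X=O(\Gamma\OPT)$.

The server travels $O(X)$ in near moves and firings, and $O(\sum R)$ at the starts of phases and the ends of windows. It travels at most $2\OPT$ with the base, and $O(\lambda\OPT)$ in flushes by Lemma~\ref{lem:flush}. The final service costs $O(\OPT)$, because every request is within distance $\OPT$ of the starting point. This proves the upper bound.

\begin{theorem}\label{thm:upper}
On the line with $n$ evenly spaced points, the deterministic online algorithm \server{} uses a buffer of capacity $k$ and has cost $O(1+\log\kappa)\cdot\OPT$, where $\kappa=\min\{k,\log n\}$.
\end{theorem}

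The bound $O(1+\log k)$ does not depend on $n$. By scaling, it holds on every finite line metric with rational distances.

\section{A Lower Bound for Deterministic Algorithms}

The parameters of the algorithm play no further role, and we reuse their names. We number the points of the line so that some are negative.

A server is \emph{lazy} if it serves every request at its own position at once, moves only when its buffer is full or the input has ended, and then goes to the nearest held request on one side. We may assume that online algorithms and optimal schedules are lazy. Indeed, given any server, keep a pointer into its trajectory. When the buffer is full, advance the pointer to the next point with a held request and go there. Such a point is found in the part of the trajectory that is already known, because the given server has by then served one of the $k$ held requests. At the end, follow the rest of the trajectory. The cost does not increase.

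A \emph{block} at $x$ consists of $k$ consecutive requests for $x$. After a block, a lazy server is at $x$. The following grouping argument, as in~\cite{B+}, lets us choose a convenient buffer size.

\begin{lemma}\label{lem:group}
Let $k\ge k_0$. If there is a $c$-competitive algorithm for buffer size $k$, then there is one on the same metric for some buffer size $k'\in[k_0,2k_0]$. This holds for deterministic and for randomized algorithms.
\end{lemma}

\begin{proof}
Let $q=\lfloor k/k_0\rfloor$ and $k'=\lceil k/q\rceil$, so that $\lfloor(k-1)/q\rfloor=k'-1$. Feed $q$ copies of each request to the given algorithm and follow its trajectory. We then hold a request only if it holds all $q$ copies, so we hold at most $k'-1$ requests before each read.

Conversely, take a lazy optimal schedule for buffer size $k'$. On the expanded input, make each of its moves when the first copy is read. If it serves the new request, it stays there and serves the other copies too. So at most $q(k'-1)\le k-1$ copies are held before each read. Thus the optimal cost of the expanded input is no larger than that of the original.
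\end{proof}

\subsection{The price of a few slots}

Our test is a variant of the instances of~\cite{BCU,B+}. Let $W=2^k$, and let $\mu_j(x)$ be the least odd multiple of $2^j$ that is greater than $x$. Note that $\mu_j(x)-x\le2^{j+1}$.

\begin{definition}[Sweep]
For $0\le u\le k-1$, the \emph{sweep of load $u$} is the following sequence. For $x=0,\dots,W-1$, \emph{part $x$} consists of a block at $x$, followed by one request, called a \emph{marker}, at each of the points $\mu_0(x),\dots,\mu_{u-1}(x)$ that has not yet received a marker in this sweep. The sweep ends with a block at $2W$ and a block at $0$.
\end{definition}

After a sweep, a lazy server is at $0$ and holds none of the requests of the sweep.

\begin{lemma}\label{lem:sweep}
Consider a sweep of load $u$.
\begin{enumerate}
\item[(a)] Suppose that a server starts at $0$ and holds $F\le k-1$ requests, all at negative points. It can serve the sweep while keeping these requests at cost $O(kW)$, and at cost $4W$ if $F+u\le k-1$.
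\item[(b)] A lazy server that holds $A$ requests at negative points at the end of the sweep travels at least $\Delta W/5$ during it, where $\Delta=A+u-(k-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), a server that moves from block to block holds exactly the $u$ markers $\mu_j(x)$ after part $x$, and travels $4W$. If there is no room for these, it serves each marker on arrival and returns. This adds $O(W)$ for each $j$.

For (b), after part $x$ the server holds at most $k-1$ requests, and at least $A$ of them are at negative points. So it has served at least $\Delta$ of the markers $\mu_j(x)$. There are thus at least $\Delta W$ pairs $(j,x)$ such that the marker $\mu_j(x)$ has been served by the end of part $x$.

Let $x+d_x$ be the rightmost point reached between the end of the block of part $x$ and the end of the next block. The server travels at least $\sum_xd_x$. In this period, the only markers to the right of $x$ are the $\mu_j(x)$. Serving $\mu_j(x)$ accounts for at most $\mu_j(x)-x$ of the pairs, and serving a marker at or to the left of $x$ accounts for none. The markers with $2^j<d_x$ account for at most $\sum_{2^j<d_x}2^{j+1}<4d_x$ pairs. The others are at distinct multiples of $2^{\lceil\log d_x\rceil}$, so at most one of them lies in $(x,x+d_x]$. Hence $\Delta W\le5\sum_xd_x$.
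\end{proof}

\subsection{The adversary}

Let $N$ be a large integer, let $\beta=4N+1$ and $g=\beta^{2N}$, and suppose that $\beta^{3N}\le k\le2\beta^{3N}$. For $i=1,\dots,g$, \emph{depot} $i$ is the point $-z_i$, where $z_i=2^iNW$. The construction fits on $2^{3k}$ points. We may assume that the servers start at $0$, since an initial block at $0$ changes costs only by an additive constant.

Fix a lazy deterministic algorithm, and let $\ALG$ be its cost. The adversary repeats the following \emph{iteration} $T$ times.
\begin{enumerate}
\item \emph{Refill} each depot at which the algorithm holds no request. The successive refills of a depot consist of $1,\beta,\dots,\beta^{N-1},1,\beta,\dots$ requests.
\item Let $a_i$ be the size of the latest refill of depot $i$, and let $A=\sum_ia_i$. Issue the sweep of load $u=k-1-A+5N$.
\end{enumerate}
We have $g\le A\le k/\beta$. So the load is valid, the algorithm does not move during refills, and it holds exactly $A$ requests when the sweep begins.

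\begin{lemma}\label{lem:adv}
On this input, $\ALG\ge TNW$ and $\OPT=O(\ALG/N+z_g)$.
\end{lemma}

\begin{proof}
In an iteration in which it visits no depot, the algorithm pays at least $NW$ by Lemma~\ref{lem:sweep}(b). Otherwise it pays at least $z_i\ge NW$, where $i$ is the farthest depot it visits. This proves the first claim. Moreover, $z_1+\dots+z_i\le2z_i$. So if we add up the distance $z_i$ of the depot over all refills, the sum is at most $2\ALG+2z_g$.

The input is now fixed, and we bound $\OPT$ by the expected cost of a random schedule. After each refill of size $\beta^{N-1}$, this schedule goes to the depot, serves the requests there, and returns to $0$. After every other refill it does so with probability $1/N$, independently. At most a $1/N$ fraction of the refills of a depot have size $\beta^{N-1}$. So the trips, together with a final one at the end of the input, have expected cost $O(\ALG/N+z_g)$.

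At depot $i$, the schedule holds at most
\[
a_i(1+\beta^{-1}+\beta^{-2}+\cdots)=\Big(1+\frac1{4N}\Big)a_i
\]
requests. It therefore never holds more than $2k/\beta\le k-1$ requests at depots.

Fix a sweep, and let $F$ be the number of requests that the schedule holds when it begins. Let $S$ be the sum of $a_i$ over the depots to which it made a trip after their latest refill. Then $S$ is a sum of independent variables in $[0,\beta^{N-1}]$, and $\E[S]\ge A/N\ge\beta^{2N}/N$. By the Chernoff bound, for large $N$,
\[
\Pr\Big[S<\frac A{2N}\Big]\le\exp\Big(-\frac{\beta^{N+1}}{8N}\Big)\le\frac1k .
\]
If $S\ge A/(2N)$, then
\[
F\le\Big(1+\frac1{4N}\Big)\Big(1-\frac1{2N}\Big)A\le A-\frac A{4N}\le A-5N,
\]
and so $F+u\le k-1$. By Lemma~\ref{lem:sweep}(a), the expected cost of the sweep is $O(W)$. All sweeps together have expected cost $O(TW)=O(\ALG/N)$.
\end{proof}

Letting $T$ grow shows that the competitive ratio is $\Omega(N)$. For general $n$ and $k$, take the largest $N$ with $6(4N+1)^{3N}\le\kappa$, so that $N=\Theta(\log\kappa/\log\log\kappa)$. Apply Lemma~\ref{lem:group} with $k_0=(4N+1)^{3N}$. The construction then needs at most $2^{6k_0}\le n$ points, and we obtain the following.

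\begin{theorem}\label{thm:det}
On the line with $n$ evenly spaced points, every deterministic online algorithm with buffer capacity $k$ has competitive ratio $\Omega(\log\kappa/\log\log\kappa)$, where $\kappa=\min\{k,\log n\}$.
\end{theorem}

\appendix
\section{A Lower Bound for Randomized Algorithms}

A constant ratio is impossible even against an oblivious adversary. The construction again uses depots and sweeps, but the refills now occur at random times.

\begin{theorem}\label{thm:rand}
On the line with $n$ evenly spaced points, every randomized online algorithm with buffer capacity $k$ has competitive ratio $\Omega(\log\log\kappa)$, where $\kappa=\min\{k,\log n\}$.
\end{theorem}

Let $N$ be large, let $g=8^N$, and suppose that $32^N\le k\le2\cdot32^N$. Let $W=2^k$. For $i=1,\dots,g$, depot $i$ is the point $-z_i$, where $z_i=2^iW$. This fits on $2^{3k}$ points. By Lemma~\ref{lem:group}, with the largest $N$ such that $6\cdot32^N\le\kappa$, it suffices to prove a bound of $\Omega(\log N)$.

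Each depot has a \emph{stage} $s\in\{0,\dots,N-1\}$, and the stages of different depots evolve independently. Let $T_i=2^ig$. From one iteration to the next, depot $i$ advances from stage $s$ to stage $s+1\bmod N$ with probability $p_{i,s}=2^s/T_i\le4^{-N}$. We take each of these chains to be stationary and indexed by all integers. The stationary probability $\pi(s)$ is proportional to $2^{-s}$, so $2^{-s-1}\le\pi(s)\le2^{-s}$. Let $\mu=\sum_s\pi(s)2^s\ge N/2$.

A \emph{cycle} of a depot begins when it enters stage $0$. The input consists of iterations $1,\dots,T$. In each iteration, every depot first receives enough requests to bring the number issued in its current cycle to $2^s$, where $s$ is its stage. Then comes the sweep of load $u=k-1-F_0$, where
\[
F_0=\big\lceil g\big(\mu-\tfrac18\ln N\big)\big\rceil .
\]

\begin{lemma}\label{lem:randopt}
$\E[\OPT]=O(TW+z_g)$.
\end{lemma}

\begin{proof}
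Call a stay of depot $i$ in stage $s$ \emph{long} if it lasts more than $h=\lceil(\ln N)/p_{i,s}\rceil$ iterations. This has probability $(1-p_{i,s})^h$, which lies in $[1/(2N),1/N]$ for large $N$. The mean length of a stay is $1/p_{i,s}$. So long stays take up at least a fraction $(\ln N)/(2N)$ of the time spent in stage $s$.

Our schedule empties a depot, just before the sweep, whenever a cycle or a long stay of that depot begins. It also empties all depots before the first sweep and at the end. In an iteration, depot $i$ enters any given stage with probability at most $1/T_i$. So its expected number of trips per iteration is at most $2/T_i$, and the trips to all depots have expected cost at most $\sum_i4z_i/T_i=4W$ per iteration.

The schedule never holds more than $g2^N<k$ requests at depots. During a sweep, it holds none at a depot that is in a long stay, and at most $2^s$ at any other depot in stage $s$. These bounds are independent variables in $[0,2^N]$, each with mean at most
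\[
\mu-\sum_s\pi(s)2^s\,\frac{\ln N}{2N}\ \le\ \mu-\frac14\ln N .
\]
By Hoeffding's inequality, their sum exceeds $F_0$ with probability at most $\exp(-2^N(\ln N)^2/32)\le1/k$. By Lemma~\ref{lem:sweep}(a), each sweep has expected cost $O(W)$.
\end{proof}

\begin{lemma}\label{lem:randalg}
Every lazy online algorithm has $\E[\ALG]=\Omega(TW\ln N)$.
\end{lemma}

\begin{proof}
Let $S_t$ be the number of requests of the current cycles that the algorithm has served by the end of iteration $t$. The current cycles have $g\mu$ requests in expectation. By Lemma~\ref{lem:sweep}(b),
\[
\E[\ALG]\ \ge\ \frac W5\sum_{t=1}^T\big(g\mu-F_0-\E[S_t]\big)\ \ge\ \frac{TW}5\Big(\frac g8\ln N-1\Big)-\frac W5\sum_{t=1}^T\E[S_t].
\]
Suppose that the algorithm visits depot $i$ in an iteration in which the depot is in stage $s$. It serves at most $2^s$ requests of the current cycle there. Given the input so far and the choices of the algorithm, the expected number of remaining iterations of the cycle, including this one, is $\sum_{s'\ge s}T_i/2^{s'}\le2T_i/2^s$. So the visit contributes at most $2T_i=2gz_i/W$ to $\sum_tS_t$ in expectation.

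The algorithm starts each iteration at $0$. Hence the sum of $z_i$ over the depots it visits in an iteration is at most twice its cost in that iteration. It follows that $\sum_t\E[S_t]\le4g\,\E[\ALG]/W$, and therefore
\[
\Big(1+\frac{4g}5\Big)\E[\ALG]\ \ge\ \frac{TW}5\Big(\frac g8\ln N-1\Big).\qedhere
\]
\end{proof}

The distribution of the input does not depend on the algorithm. Letting $T$ grow in Lemmas~\ref{lem:randopt} and~\ref{lem:randalg} gives a ratio of $\Omega(\log N)$, which proves Theorem~\ref{thm:rand}.

\end{document}
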